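# Minimal bad arrays over RCA₀ and the strength of the three-element antichain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freund, Pakhomov and Soldà proved that Simpson's and Laver's minimal bad array lemmas are equivalent to $\Pi^1_2$-comprehension over $\mathsf{ATR}_0$. We prove these equivalences over $\mathsf{RCA}_0$. We also determine the exact strength of the variant in which the ranking is the order itself: it is equivalent to the implication $\mathsf{ATR}_0\to\Pi^1_2\text{-}\mathsf{CA}_0$. For this we show that the statement "the three-element antichain is a better quasi order" is equivalent to $\mathsf{ATR}_0$ over $\mathsf{RCA}_0$, which answers a question of Marcone and Montalbán.

## 1. Introduction

### Definitions

All orders are countable. We identify subsets of $\mathbb N$ with their increasing enumerations, and write $\sqsubset$ for "proper initial segment". For infinite $X$ put $SX=X\setminus\{\min X\}$. The *orbit* of $X$ is the sequence $X,SX,S^2X,\dots$

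A *block* with infinite *base* $V\subseteq\mathbb N$ is a set $B$ of nonempty finite subsets of $V$ such that every $X\in[V]^\omega$ has exactly one initial segment in $B$. It is a *barrier* if no element is a proper subset of another.

A *$Q$-array* is a map $f:B\to Q$ on a block. We write $f(X)=f(s)$ when $B\ni s\sqsubset X$. The array is *bad* if $f(X)\not\le_Q f(SX)$ for all $X\in[V]^\omega$. A quasi order $Q$ is a *better quasi order* (bqo) if there is no bad $Q$-array on a barrier. The antichain with $n$ elements is denoted by $\bar n$.

A *partial ranking* of $Q$ is a well-founded partial order $\le'$ on $Q$ that is contained in $\le_Q$. For arrays $g,f$ with bases $W,V$, we write $g\le' f$ if $W\subseteq V$ and $g(X)\le' f(X)$ for all $X\in[W]^\omega$. We write $g<'f$ if all these inequalities are strict. A bad array $f$ is *$\le'$-minimal* if there is no bad $g<'f$.

We consider the following principles.

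- $\mathsf{MBA}$ (Simpson's version). For every partial ranking $\le'$ of a quasi order and every bad array $f_0$, there is a $\le'$-minimal bad array $f\le' f_0$.
- $\mathsf{MBA}^\exists$. For every partial ranking $\le'$ of a quasi order that is not bqo, there is a $\le'$-minimal bad array.
- $\mathsf{MBA}^{\le}$ and $\mathsf{MBA}^-$. These are the restrictions of $\mathsf{MBA}$ and $\mathsf{MBA}^\exists$, respectively, to well-founded partial orders $Q$ with ${\le'}={\le_Q}$.

Laver's version uses a different comparison. Say that $g:C\to Q$ *refines* $f:B\to Q$ if the base of $C$ is contained in that of $B$ and each $t\in C$ satisfies one of the following:

1. $t\in B$ and $g(t)=f(t)$;
2. there is $s\in B$ with $s\sqsubset t$ and $g(t)<'f(s)$.

The refinement is *proper* if the second case occurs for some $t$.

- $\mathsf{LMBA}$ (Laver's version). For every partial ranking of a quasi order, every bad array has a bad refinement that has no proper bad refinement.

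### Previous results

Freund, Pakhomov and Soldà [4] proved that $\mathsf{MBA}$ and $\mathsf{LMBA}$ are equivalent to $\Pi^1_2$-comprehension over $\mathsf{ATR}_0$.

Freund, Marcone, Pakhomov and Soldà [3] then considered weaker base theories. They showed that $\mathsf{MBA}$ implies $\mathsf{ACA}_0$ over $\mathsf{RCA}_0$. They also showed that $\mathsf{MBA}^-$ is equivalent to $\Pi^1_2$-comprehension over $\mathsf{ATR}_0$, but does not imply $\mathsf{ATR}_0$ over $\mathsf{ACA}_0$.

It is classical that $\mathsf{ATR}_0$ proves that $\bar3$ is bqo. Marcone [7, Question 3.3] and Montalbán [9, Question 25] asked whether a weaker system suffices. Freund [2] showed that the statement implies $\mathsf{ACA}_0^+$, and he derived $\mathsf{ATR}_0$ from the assumption that $\bar3$ is $\Delta^0_2$-bqo.

To our knowledge, these are the best previous bounds.

### New results

**Theorem A.** *Over $\mathsf{RCA}_0$, each of $\mathsf{LMBA}$, $\mathsf{MBA}$ and $\mathsf{MBA}^\exists$ is equivalent to $\Pi^1_2\text{-}\mathsf{CA}_0$.*

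This removes the assumption $\mathsf{ATR}_0$ from the main theorem of [4]. That paper states Laver's version for arbitrary reflexive relations. This form follows from $\Pi^1_2\text{-}\mathsf{CA}_0$ and implies $\mathsf{LMBA}$, so Theorem A covers it as well.

**Theorem B.** *Over $\mathsf{RCA}_0$, the statement that $\bar3$ is bqo is equivalent to $\mathsf{ATR}_0$.*

Theorem B allows us to classify the two remaining principles. We regard the finitely axiomatizable theories $\mathsf{ATR}_0$ and $\Pi^1_2\text{-}\mathsf{CA}_0$ as sentences.

**Theorem C.**

1. *$\mathsf{RCA}_0$ proves $\mathsf{MBA}^-\leftrightarrow(\mathsf{ATR}_0\to\Pi^1_2\text{-}\mathsf{CA}_0)$.*
2. *$\mathsf{ACA}_0$ proves $\mathsf{MBA}^{\le}\leftrightarrow(\mathsf{ATR}_0\to\Pi^1_2\text{-}\mathsf{CA}_0)$.*
3. *A theory $\mathsf T\supseteq\mathsf{RCA}_0$ proves $\mathsf{MBA}^-\leftrightarrow\Pi^1_2\text{-}\mathsf{CA}_0$ if and only if $\mathsf T$ proves $\mathsf{ATR}_0$.*

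Thus Theorem A depends on the freedom to choose the ranking, and not on the requirement that $f$ lie below a given array.

## 2. Quoted results and conventions

We use the following results.

- **(K1)** [4, Theorem 1.3], [3, Theorem 4.2]. $\Pi^1_2\text{-}\mathsf{CA}_0$ proves $\mathsf{LMBA}$, and $\mathsf{ATR}_0+\mathsf{MBA}^-$ proves $\Pi^1_2\text{-}\mathsf{CA}_0$.
- **(K2)** [2, Corollaries 2.11 and 2.13]. Over $\mathsf{RCA}_0$, if $\bar3$ is bqo, then $\mathsf{ACA}_0$ holds and every finite quasi order is bqo.
- **(K3)** [1, Theorem 5.12]. Over $\mathsf{WKL}_0$, a bqo admits no bad array on any block.
- **(K4)** [3, Corollary 2.6]. Over $\mathsf{RCA}_0$, $\bar3$ is bqo if and only if $1\oplus2$ is. Here $1\oplus2$ is a two-element chain together with a point incomparable to both its elements.
- **(K5)** [3, Lemma 4.3]. Over $\mathsf{RCA}_0$, if $Q$ is a well-founded partial order, then the following relation on its nonempty subsets of size at most three is well-founded: $a\prec b$ if each $p\in a$ is strictly below some $q\in b$.

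We also use standard facts from [11]. Over $\mathsf{RCA}_0$:

- $\mathsf{ACA}_0$ is equivalent to the existence of ranges of injections (Lemma III.1.3), and it proves König's lemma.
- $\mathsf{ATR}_0$ is equivalent to $\Sigma^1_1$-separation (Theorem V.5.1), and it proves the clopen Ramsey theorem.
- $\Pi^1_1\text{-}\mathsf{CA}_0$ is equivalent to the existence of $\{n:T_n\text{ has a path}\}$ for every sequence of trees $T_n\subseteq\mathbb N^{<\omega}$ (Lemma VI.1.1), and it implies $\mathsf{ATR}_0$.

"Well-founded" means that there is no infinite descending sequence. In $\mathsf{RCA}_0$, this implies that every nonempty subset has a minimal element. The base of a block exists in $\mathsf{RCA}_0$ by [1]. In the Kleene–Brouwer order, $\sigma<_{KB}\tau$ holds if $\sigma$ properly extends $\tau$ or is smaller at the first place where they differ.

We call a map $[V]^\omega\to\mathbb N$ *continuous* if it is computed by an algorithm, with fixed set parameters, that halts on every $X\in[V]^\omega$. Such a map is given by an array. Its block consists of the $\sqsubset$-minimal nonempty $s\subseteq V$ on which the algorithm halts within $|s|$ steps while reading only entries of $s$.

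## 3. Proof of Theorem A

A linear order $L$ with underlying set contained in $\mathbb N$ has the partial ranking
$$p\le^*q\quad:\Longleftrightarrow\quad p\le_Lq\ \text{ and }\ p\le_{\mathbb N}q .$$
A descending sequence in $L$ is a bad array on the barrier $[\mathbb N]^1$. Hence $\mathsf{MBA}^\exists$ implies the following principle.

> $\mathsf{LIN}$: Every ill-founded linear order has a $\le^*$-minimal bad array.

We show that $\mathsf{LIN}$ implies $\Pi^1_1\text{-}\mathsf{CA}_0$. Throughout this section we work in $\mathsf{RCA}_0$.

Let $f:B\to L$ be bad, with base $V$. By linearity, $f$ strictly decreases along every orbit. If $s\in B$ and $Y\in[V]^\omega$ satisfy $\max s<\min Y$, then $Y=S^{|s|}(s\cup Y)$. Therefore
$$\max s<\min Y\quad\Longrightarrow\quad f(Y)<_Lf(s).\tag{1}$$

Cut $V$ into consecutive pieces $s_0,s_1,\ldots\in B$, so that $s_0\sqsubset V$, $s_1\sqsubset V\setminus s_0$, and so on. Put $a_k=f(s_k)$. By (1), we have $a_0>_La_1>_L\cdots$, and every value of $f$ belongs to the upward closed class
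$$U_f=\{p\in L:\exists k\ a_k\le_Lp\}.$$
This class is $\Sigma^0_1$, so it need not exist as a set.

**Lemma 3.1.** *If $f$ is $\le^*$-minimal bad and $U_f$ exists as a set, then $L\setminus U_f$ is well-founded.*

*Proof.* Suppose that $d_0>_Ld_1>_L\cdots$ lie outside $U_f$. Since $(a_k)$ is descending, $\Sigma^0_1$-bounding gives for each $j$ a number $k$ such that
$$a_k\le_Lp\quad\text{for all }p\in U_f\text{ with }p\le_{\mathbb N}d_j.\tag{2}$$
This condition is decidable from the set $U_f$. Let $k(j)$ be the least such $k$.

Choose $w_0<w_1<\cdots$ in $V$ with $w_j>\max s_{k(j)}$, and let $W=\{w_j:j\in\mathbb N\}$. Then $g(\{w_j\})=d_j$ defines a bad array on $[W]^1$.

Let $X\in[W]^\omega$ have minimum $w_j$. We have $f(X)\in U_f$ and $d_j\notin U_f$, so $d_j<_Lf(X)$. By (1) we have $f(X)<_La_{k(j)}$, so (2) forces $d_j<_{\mathbb N}f(X)$. Thus $g<^*f$, contradicting minimality. ∎

**Lemma 3.2.** *$\mathsf{LIN}$ implies $\mathsf{ACA}_0$.*

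*Proof.* Let $h:\mathbb N\to\mathbb N$ be injective. Say that $i$ is *true at* $n\ge i$ if $h(j)>h(i)$ for all $j\in(i,n]$. Say that $i$ is *true* if it is true at every $n\geq i$. There are arbitrarily large true numbers, because $h$ attains a minimum on each final segment of $\mathbb N$.

We use the familiar linear order $<_K$ on $\mathbb N$ (compare [8]) that satisfies
$$j<_Ki\iff i\text{ is true at }j\qquad\text{for }i<j.\tag{3}$$
To obtain it, let $\sigma_i$ be the characteristic string of $\{h(0),\dots,h(i)\}$ on the interval $[0,h(i)]$, and put $i<_Kj$ if $\sigma_i<_{KB}\sigma_j$. To check (3), let $i<j$. If $i$ is true at $j$, then $\sigma_j$ properly extends $\sigma_i$. Otherwise the strings first differ at $m=\min\{h(l):i<l\le j\}$, where $\sigma_i(m)=0$ and $\sigma_j(m)=1$.

Let $L=\{(i,n):i\le n\text{ and }i\text{ is true at }n\}$, ordered by
$$(i,n)<_L(j,m)\iff i<_Kj\ \text{ or }\ (i=j\text{ and }n>m).$$
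If $i$ is true, its *column* $(i,i),(i,i+1),\dots$ is a descending sequence in $L$. So $\mathsf{LIN}$ gives a $\le^*$-minimal bad array $f$. Write $a_k=(i_k,n_k)$. The sequence $(i_k)$ is non-increasing with respect to $<_K$.

Suppose that it is eventually constant, with value $i$. Then $n_k\to\infty$. Hence $i$ is true and $U_f=\{(j,n)\in L:i\le_Kj\}$, which exists as a set. Take a true $j>i$. By (3) we have $j<_Ki$, so the column of $j$ is a descending sequence outside $U_f$. This contradicts Lemma 3.1.

Thus $(i_k)$ decreases infinitely often. So for each $k$ there are arbitrarily large numbers $j$ with $j<_Ki_k$. By (3), every $i_k$ is true.

Given $m$, search for $k$ with $h(i_k)\ge m$. Such a $k$ exists since $h$ is injective. Then $m$ is in the range of $h$ if and only if $m\in\{h(0),\dots,h(i_k)\}$. So the range exists. ∎

The next step uses leftmost paths, as in the analysis of minimal bad sequences by Marcone and Simpson [6, Theorem 6.5].

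**Proposition 3.3.** *$\mathsf{LIN}$ implies $\Pi^1_1\text{-}\mathsf{CA}_0$.*

*Proof.* By Lemma 3.2 we may use $\mathsf{ACA}_0$. We first show that every tree $T\subseteq\mathbb N^{<\omega}$ with a path has a lexicographically least path.

Apply $\mathsf{LIN}$ to $(T,<_{KB})$, obtaining $f$ and $(a_k)$. By arithmetical induction on $m$, the restriction $a_k{\restriction}m$ is defined and constant for all large $k$. Indeed, once it is constant, at most one further $a_k$ has length $m$, and the values $a_k(m)$ are non-increasing from then on. So the $a_k$ converge to a path $P$ of $T$.

Suppose that a path $P'$ first differs from $P$ at $m$, and that $P'(m)<P(m)$. The strings $P'{\restriction}(m+1+j)$ for $j\in\mathbb N$ form a descending sequence. They lie below $a_k$ for all large $k$, and hence for all $k$. As $U_f$ exists by arithmetical comprehension, this contradicts Lemma 3.1. So $P$ is the least path.

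Now let $(T_n)$ be a sequence of trees. Let $T_n^+$ consist of the strings $0^\frown\sigma$ with $\sigma\in T_n$ and all finite strings of ones, including the empty string. Fix a pairing bijection $\langle n,k\rangle$ that is increasing in $k$, and write $(\tau)_n(k)=\tau(\langle n,k\rangle)$. The tree
$$T=\{\tau:(\tau)_n\in T_n^+\text{ for all }n\}$$
has the constant path $1$. Let $P$ be its least path.

If $(P)_n(0)=0$, then $T_n$ has a path. Conversely, if $T_n$ had a path $Z$ while $(P)_n(0)=1$, then replacing $(P)_n$ by $0^\frown Z$ would give a smaller path. Hence $\{n:T_n\text{ has a path}\}=\{n:(P)_n(0)=0\}$ exists. ∎

**Proof of Theorem A.** By (K1), $\Pi^1_2\text{-}\mathsf{CA}_0$ implies $\mathsf{LMBA}$.

As noted in [4], $\mathsf{LMBA}$ implies $\mathsf{MBA}$ over $\mathsf{RCA}_0$. We recall the argument. Let $f:B\to Q$ be a bad refinement of $f_0$ with no proper bad refinement. Then $f\le'f_0$. Suppose that $g<'f$ is bad, with block $C$ and base $W$. The $\sqsubset$-minimal $t\subseteq W$ that properly extend both an element of $B$ and an element of $C$ form a block. Represented on this block, $g$ is a proper bad refinement of $f$, a contradiction.

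Clearly $\mathsf{MBA}$ implies $\mathsf{MBA}^\exists$. Finally, $\mathsf{MBA}^\exists$ implies both $\mathsf{LIN}$ and $\mathsf{MBA}^-$. Proposition 3.3 gives $\mathsf{ATR}_0$, and then (K1) gives $\Pi^1_2\text{-}\mathsf{CA}_0$. ∎

## 4. Proof of Theorem B

In $\mathsf{ATR}_0$, the clopen Ramsey theorem shows that every $\bar3$-array is constant on some $[W]^\omega$. So $\bar3$ is bqo.

For the converse, work in $\mathsf{RCA}_0$ and **assume in Lemmas 4.1–4.3 that $\bar3$ is bqo**. By (K2) and (K3), we have $\mathsf{ACA}_0$, and no continuous map from $[\mathbb N]^\omega$ to a finite antichain is bad.

The first lemma is a standard parity argument from the theory of colourings of the shift graph (compare [5]).

**Lemma 4.1.** *Every continuous map $c$ from $[\mathbb N]^\omega$ to a finite set is constant on some orbit.*

*Proof.* Otherwise
$$\ell(X)=\min\{j:c(S^jX)\ne c(S^{j+1}X)\}$$
is defined for every $X$, and so it is continuous. If $c(X)=c(SX)$, then $\ell(SX)=\ell(X)-1$. Hence $X\mapsto(c(X),\ \ell(X)\bmod2)$ is a bad array into a finite antichain, a contradiction. ∎

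A single application of Lemma 4.1, with six colours, stabilizes countably many colourings at once.

**Lemma 4.2.** *Let $c_n:[\mathbb N]^\omega\to\{0,1\}$, for $n\in\mathbb N$, be continuous maps computed by one algorithm with input $n$. Then there is an $X$ such that $c_n(S^jX)=c_n(S^{j+1}X)$ whenever $n<j$.*

*Proof.* Let $d(X)$ be the least $n<\min X$ with $c_n(X)\ne c_n(SX)$. If there is none, let $d(X)=\min X$. Apply Lemma 4.1 to
$$c(X)=\Big(\operatorname{sign}\big(d(SX)-d(X)\big),\ c_{d(X)}(X)\Big)\in\{-1,0,1\}\times\{0,1\}.$$
We get an $X$ such that $c$ is constant on the sets $X_j=S^jX$. Put $d_j=d(X_j)$.

The common sign is not $-1$, since the $d_j$ are natural numbers.

Suppose that it is $0$, say $d_j=n$ for all $j$. Then $d_1=d_0\le\min X_0<\min X_1$. So the definition of $d_1$ gives $c_n(X_1)\ne c_n(X_2)$. These two values are the second components of $c(X_1)$ and $c(X_2)$, a contradiction.

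So the sign is $1$, and $d_j\ge j$ for all $j$. For $n<j$ we have $n<d_j$, whence $c_n(X_j)=c_n(X_{j+1})$. ∎

We now evaluate well-founded games, by defining a continuous guess for the value of each position. Convergence of arbitrary guesses would not suffice: a position could be guessed to be winning at every stage, while the proposed winning move tends to infinity. We therefore guess "winning" only when the proposed move does not increase under the shift.

**Lemma 4.3.** *For every tree $T\subseteq\mathbb N^{<\omega}$ without an infinite path, there is a map $v:T\to\{0,1\}$ such that, for all $\sigma\in T$,*
$$v(\sigma)=1\iff\exists n\,\big(\sigma^\frown n\in T\text{ and }v(\sigma^\frown n)=0\big).\tag{4}$$

*Proof.* For $\sigma\in T$ and $X\in[\mathbb N]^\omega$, consider the following recursive algorithm:
$$w_\sigma(X)=\begin{cases}\text{the least }n<\min X\text{ with }\sigma^\frown n\in T\text{ and }v_{\sigma^\frown n}(X)=0,&\text{if there is one},\\ \min X,&\text{otherwise},\end{cases}$$
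$$v_\sigma(X)=\begin{cases}0,&\text{if }w_\sigma(X)<w_\sigma(SX),\\1,&\text{otherwise}.\end{cases}$$

We check that it halts, without using transfinite recursion. Fix $\sigma$ and $X=\{x_0<x_1<\cdots\}$. A call $v_\tau(S^jX)$ makes finitely many immediate calls to $v$. They have the form $v_{\tau^\frown n}(S^jX)$ or $v_{\tau^\frown n}(S^{j+1}X)$, with $n<x_{j+1}$ and $\tau^\frown n\in T$. Consequently, each call at depth $r$ in the computation of $v_\sigma(X)$ has the form $v_{\sigma^\frown\rho}(S^jX)$, where $j\le r=|\rho|$ and $\rho$ belongs to
$$\{\rho:\sigma^\frown\rho\in T\text{ and }\rho(i)<x_{i+1}\text{ for all }i<|\rho|\}.$$
This tree is finitely branching and has no infinite path. By König's lemma it is finite. So the depth of the recursion is bounded, and the computation halts.

The maps $v_\sigma$ are thus continuous and computed by one algorithm. Apply Lemma 4.2, with $c_n=v_\sigma$ if $n$ codes $\sigma\in T$ and $c_n=0$ otherwise. We get an orbit $X_j=S^jX$ such that
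$$v(\sigma)=\lim_jv_\sigma(X_j)$$
exists for every $\sigma\in T$. The map $v$ exists by arithmetical comprehension. We verify (4).

Suppose that $v(\sigma)=1$. Then $w_\sigma(X_j)$ is eventually non-increasing, so it is eventually equal to some $n$. For all large $j$ we have $n<\min X_j$, and therefore $\sigma^\frown n\in T$ and $v_{\sigma^\frown n}(X_j)=0$. Hence $v(\sigma^\frown n)=0$.

Suppose that $v(\sigma)=0$. Then $w_\sigma(X_j)$ is eventually strictly increasing. If $\sigma^\frown n\in T$, then for all large $j$ we have $n<w_\sigma(X_j)$, and therefore $v_{\sigma^\frown n}(X_j)=1$. Hence $v(\sigma^\frown n)=1$. ∎

**Proof of Theorem B.** It remains to derive $\Sigma^1_1$-separation from Lemma 4.3. We use the usual game argument (compare [11, §V.8]).

By the Kleene normal form, available in $\mathsf{ACA}_0$, it suffices to consider nonempty trees $T^0_n,T^1_n$ such that for each $n$ at most one of the two has a path. We must find a set that contains $n$ whenever $T_n^0$ has a path, and omits $n$ whenever $T_n^1$ has a path.

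Let $G_n$ be the tree of finite sequences whose entries at even positions form an element of $T_n^0$ and whose entries at odd positions form an element of $T_n^1$. No $G_n$ has a path. So Lemma 4.3 applies to
$$T=\{\langle\rangle\}\cup\{n^\frown\sigma:n\in\mathbb N,\ \sigma\in G_n\}.$$
Let $v$ satisfy (4), and call $v(n^\frown\sigma)$ the *value* of $\sigma\in G_n$. All children of a node of value $0$ have value $1$, and a node of value $1$ has a child of value $0$.

Suppose that $T_n^0$ has a path $P$ and $v(\langle n\rangle)=0$. Start at the root of $G_n$. At even positions, append the next entry of $P$, which leads to a node of value $1$. At odd positions, move to the least child of value $0$. This produces a path of $G_n$, which is impossible.

Suppose that $T_n^1$ has a path $P$ and $v(\langle n\rangle)=1$. Now move to the least child of value $0$ at even positions, and follow $P$ at odd positions. Again we get a path of $G_n$.

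Hence $\{n:v(\langle n\rangle)=1\}$ is the required separating set. ∎

**Corollary 4.4.** *Over $\mathsf{RCA}_0$, each of the following is equivalent to $\mathsf{ATR}_0$:*

1. *the disjoint union of two bqos is bqo;*
2. *the product of two bqos is bqo;*
3. *if $Q$ is bqo, then so is the set $Q^{<\omega}$ of finite sequences under Higman's embedding order.*

*Proof.* $\mathsf{RCA}_0$ proves that $\bar2$ is bqo [7, Lemma 3.2]. Applied to $\bar 2$, each construction yields an order containing $\bar3$. So each statement implies $\mathsf{ATR}_0$ by Theorem B.

Conversely, by the clopen Ramsey theorem, a bad array into a union or product restricts to one that is bad in a single summand or coordinate. Statement 3 was proved in $\mathsf{ATR}_0$ by Pakhomov and Soldà [10]. ∎

## 5. Proof of Theorem C

Let $(Q,\le)$ be a well-founded partial order. A *bad triple* is a three-element subset in which some element is incomparable to both others. It is thus a copy of $\bar3$ or $1\oplus2$. Call a subset of $Q$ *thin* if it contains no bad triple.

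By (K5), every downward closed set that is not thin contains a $\prec$-minimal bad triple $\tau$. For such a triple, the downward closed set
$$\tau^<=\{q:q<p\text{ for some }p\in\tau\}$$
is thin.

The use of minimal triples, and Proposition 5.2 below, come from [3, §4]. We need the following local form of the argument that thin well-founded orders are bqo.

**Lemma 5.1** ($\mathsf{RCA}_0$). *Let $g$ be a $Q$-array with base $V$. Suppose that for every $X\in[V]^\omega$ the downward closure of $\{g(X),g(SX),g(S^2X)\}$ is thin. Then $g$ is not bad.*

*Proof.* Incomparable elements $p,q$ of a thin, downward closed set have the same strict predecessors. Indeed, if $r<p$ and $r\not<q$, then $q$ is incomparable to both $r$ and $p$.

Suppose that $g$ is bad. For each $X$, either $g(SX)<g(X)$, in which case we call $X$ a *drop*, or the two values are incomparable. In both cases, every strict predecessor of $g(SX)$ is a strict predecessor of $g(X)$.

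Being a drop is witnessed by a finite initial segment. Suppose that there are drops with arbitrarily large minimum. Concatenating witnesses, we obtain a set $Z$ and indices $j_0<j_1<\cdots$ such that each $S^{j_i}Z$ is a drop. Put $p_j=g(S^jZ)$. From $p_{j_{i+1}+1}<p_{j_{i+1}}$ and $j_i+1\le j_{i+1}$, the previous paragraph gives $p_{j_{i+1}+1}<p_{j_i+1}$. This contradicts well-foundedness.

So there is a final segment $V'$ of $V$ such that $[V']^\omega$ contains no drops. For $X\in[V']^\omega$, the value $g(SX)$ is incomparable to both $g(X)$ and $g(S^2X)$. Thinness forces $g(X)=g(S^2X)$.

Choose $u\sqsubset V'$ of even length that extends an element of the block of $g$, and put $Y=V'\setminus u$. Then
$$g(Y)=g(u\cup Y)=g(u\cup SY)=g(SY),$$
which contradicts badness. ∎

**Proposition 5.2** ($\mathsf{RCA}_0$). *If $\bar3$ is not bqo, then $\mathsf{MBA}^-$ holds.*

*Proof.* Suppose that $Q$ is not bqo. By Lemma 5.1 it is not thin. Take a bad triple $\tau$ such that $\tau^<$ is thin. By the assumption and (K4), there is a bad array $f$ with values in $\tau$. Any $g<f$ has its values in $\tau^<$, so it is not bad by Lemma 5.1. ∎

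This argument does not produce an array below a given $f_0$, since there may be no single triple below the values of $f_0$. We therefore let the triple vary.

**Proposition 5.3** ($\mathsf{ACA}_0$). *If $\bar3$ is not bqo, then $\mathsf{MBA}^\le$ holds.*

*Proof.* Let $f_0$ be a bad $Q$-array with base $V$.

*Step 1: a countdown function.* We construct a continuous $r:[\mathbb N]^\omega\to\mathbb N$ such that $r(SX)=r(X)-1$ whenever $r(X)>0$, and such that $r$ takes the value $3$ infinitely often on every orbit.

Reindexing the base of a bad $\bar3$-array gives a continuous $c:[\mathbb N]^\omega\to\{0,1,2\}$ with $c(X)\ne c(SX)$ for all $X$. For $X=\{x_0<x_1<\cdots\}$ and $k=1,2,3$, put
$$c_k(X)=c(\{x_0,x_k,x_{2k},\dots\}).$$
Then $c_k(X)\ne c_k(S^kX)$. Let $C(X)<27$ code $(c_1(X),c_2(X),c_3(X))$, so that $C(X)\ne C(S^kX)$ for $k=1,2,3$.

Call $X$ *marked* if $C(X)>C(S^kX)$ for $k=1,2,3$. On a given orbit, consider the largest value of $C$ that occurs infinitely often. Every sufficiently late occurrence of it is marked, while the three preceding positions are not. So $r(X)=\min\{j:S^jX\text{ is marked}\}$ is as required.

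*Step 2: a bad array with small values.* Call $q\in Q$ *small* if $\{p:p\le q\}$ is thin. We construct a bad $f_1\le f_0$ all of whose values are small.

If $\tau^<$ is thin, then all elements of $\tau$ are small, because adding a greatest element to a thin set keeps it thin. So below every $q$ that is not small there is a bad triple of small elements. Let $\tau(q)$ be the one with the least code. For small $q$, put $\tau(q)=\{q\}$. The map $q\mapsto\tau(q)$ exists by arithmetical comprehension. Write $\tau_X=\tau(f_0(X))$.

Say that a set $A$ *beats* a set $A'$ if for each $y\in A'$ there is an $x\in A$ with $x\not\le y$. A bad triple beats every set of small elements.

Fix for each bad triple $\tau$ a labelling $\tau=\{a,b,b'\}$ such that $a$ is incomparable to $b$ and $b'$, and $b'\not\le b$. Put
$$\tau^0=\tau,\qquad\tau^1=\{a,b\},\qquad\tau^2=\{b,b'\},\qquad\tau^3=\{a\}.$$
Then $\tau^{i+1}$ beats $\tau^i$ for $i<3$.

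For $X\in[V]^\omega$, define a nonempty set $A(X)\subseteq\tau_X$ by the first applicable clause:

- (i) If some $p\in\tau_X$ satisfies $p\not\le f_0(SX)$, let $A(X)=\{p\}$ for the one with the least code.
- (ii) If $i=r(X)\le3$ and $\tau_X=\tau_{SX}=\dots=\tau_{S^iX}$, let $A(X)=\tau_X^i$.
- (iii) Otherwise let $A(X)=\tau_X$.

Since $f_0$ is bad, clause (i) applies whenever $f_0(X)$ is small. So $\tau_X$ is a triple in clauses (ii) and (iii).

We claim that $A(X)$ beats $A(SX)$. This is clear in case (i), and whenever $A(X)$ is a whole triple. There remains case (ii) with $i\ge1$. If $i=1$, it suffices to note that $A(SX)\subseteq\tau_{SX}=\tau_X^0$. If $i\ge2$, then $\tau_{SX}=\tau_{S^2X}$ lies below $f_0(S^2X)$. So (i) does not apply to $SX$, and (ii) gives $A(SX)=\tau_X^{i-1}$. This proves the claim.

Next, every orbit contains a $Y$ such that $A(Y)$ is a singleton. To see this, suppose that (i) never applies on the orbit of $X$. Then each $\tau_{S^jX}$ is a bad triple of small elements below $f_0(S^{j+1}X)$. So the codes of the $\tau_{S^jX}$ are non-increasing in $j$, and hence eventually constant. At a sufficiently late position with $r=3$, clause (ii) gives a singleton.

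Now define $f_1(X)\in A(X)$ by recursion on the least $j$ such that $A(S^jX)$ is a singleton. If $j=0$, take the unique element of $A(X)$. Otherwise take the $x\in A(X)$ with least code such that $x\not\le f_1(SX)$. By the claim, $f_1$ is well defined and bad. It is continuous, its values are small, and $f_1\le f_0$.

*Step 3: minimality.* Suppose that there is no minimal bad array below $f_0$. We show that for every bad $f\le f_0$ there is a bad $g\le f$ such that
$$g(X)\le f(SX)\quad\text{for all infinite subsets }X\text{ of the base of }g.\tag{5}$$

Let $f'(X)$ be the minimal element of $\{p:p\le f(X),\ p\not\le f(SX)\}$ with the least code. This set is nonempty because $f$ is bad. The choice is an arithmetical function of the pair $(f(X),f(SX))$, so $f'$ is continuous. We have $f'\le f$, and $f'$ is bad because $f'(SX)\le f(SX)$. By assumption there is a bad $g<f'$. The minimality of the element $f'(X)$ gives (5).

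Apply this to $f_1$ to get $f_2$, and then to $f_2$ to get $f_3$. For every infinite subset $X$ of the base of $f_3$, we have
$$f_3(X)\le f_2(SX)\le f_1(S^2X)$$
and
$$f_3(SX),\ f_3(S^2X)\le f_2(S^2X)\le f_1(S^2X).$$
Since $f_1(S^2X)$ is small, Lemma 5.1 shows that $f_3$ is not bad, a contradiction. ∎

**Proof of Theorem C.** Clearly $\mathsf{MBA}^\le$ implies $\mathsf{MBA}^-$. By (K1), the latter implies $\mathsf{ATR}_0\to\Pi^1_2\text{-}\mathsf{CA}_0$.

Conversely, assume this implication. If $\mathsf{ATR}_0$ holds, we get $\Pi^1_2\text{-}\mathsf{CA}_0$, and hence $\mathsf{MBA}$ and both restricted principles. If $\mathsf{ATR}_0$ fails, then $\bar3$ is not bqo by Theorem B. Proposition 5.2 then gives $\mathsf{MBA}^-$, and over $\mathsf{ACA}_0$ Proposition 5.3 gives $\mathsf{MBA}^\le$. This proves parts 1 and 2.

For part 3, if $\mathsf T$ proves $\mathsf{ATR}_0$, then it proves the equivalence by part 1. Conversely, suppose that $\mathsf T$ proves $\mathsf{MBA}^-\to\Pi^1_2\text{-}\mathsf{CA}_0$. By part 1, the theory $\mathsf T+\neg\mathsf{ATR}_0$ proves $\mathsf{MBA}^-$, hence $\Pi^1_2\text{-}\mathsf{CA}_0$, and hence $\mathsf{ATR}_0$. So $\mathsf T$ proves $\mathsf{ATR}_0$. ∎
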